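\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{ansatz}{Ansatz}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\vs}{\varsigma}
\numberwithin{equation}{section}

\title[Non-Soliton Blow-ups and Translating Singularities]{Non-Soliton Blow-ups and Translating Singularities of Embedded Lagrangian Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every complex dimension $m\geq 3$, we construct a compact, embedded, almost-calibrated Lagrangian mean curvature flow in a flat torus whose finite-time singularity has a smooth, connected blow-up limit that is not a soliton. Special Lagrangians and translators therefore do not exhaust the singularity models of zero-Maslov flows. The construction uses an Ansatz in which the Joyce--Lee--Tsui translators are given a variable speed and direction.

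We also show that every Joyce--Lee--Tsui translator in $\C^m$, $m \geq 2$, is the Type II blow-up of a compact almost-calibrated flow that stays embedded up to the singular time.
\end{abstract}

\maketitle

\section{Introduction}

The programme of Thomas--Yau and Joyce \cite{Joyce} seeks special Lagrangians in Calabi--Yau manifolds by running the mean curvature flow. Finite-time singularities cannot be avoided \cite{Neves13}, so the programme depends on describing them. For zero-Maslov flows they are never of Type I, and their tangent flows are unions of special Lagrangian cones \cite{Wang, Neves07}. Finer information is carried by the \emph{blow-up limits} at a singular point $(p,T)$, by which we mean the smooth limits of
\[ \lambda_i^{-1}\big(L_{t_i+\lambda_i^2t}-p_i\big),\qquad p_i\to p,\quad T\geq t_i\to T,\quad \lambda_i\to 0. \]

It is conjectured that these singularities are modelled on special Lagrangians and translating solitons. This conjecture motivates the constructions of Su--Wood \cite{SW}, and is supported in $\C^2$ by the work of Lotay--Schulze--Sz\'ekelyhidi \cite{LSS}. It raises two questions. Is every blow-up limit a soliton? And do the non-flat almost-calibrated translators occur at all? The second question was asked by Joyce--Lee--Tsui \cite{JLT} and Neves--Tian \cite{NT} for the translators of \cite{JLT}.

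In this paper we answer the first question negatively for $m\geq3$, and the second positively for $m\geq 2$. Both answers come from one Ansatz. A Joyce--Lee--Tsui translator in $\C^n\times\C$ is determined by a \emph{profile}, consisting of explicit functions $w_1,\dots,w_n:\R\to\C$ and $\vartheta,\gamma:\R\to\R$ recalled in Section \ref{sec-jlt}. For $\xi\in\R^n$ we write $\xi w=(\xi_1w_1,\dots,\xi_nw_n)$.

\begin{ansatz}\label{ans}
Given a profile and smooth functions $\sigma$ and $\nu\geq0$ of $(y,t)\in\R^d\times\R$, define
\[ \Lambda_t(\sigma,\nu):=\Big\{\Big(\xi w(s),\ y+i\big(\vartheta(s)\nabla\sigma+\gamma(s)\nabla\nu\big)\Big)\ :\ |\xi|^2=2\sigma+\nu s^2\Big\}\subset\C^n\times\C^d, \]
where $\xi\in\R^n$, $s\in\R$, $y\in\R^d$, and $\nabla$ is the gradient in $y$.
\end{ansatz}

Call a flow a \emph{soliton} if its time-slices all differ by rigid motions and dilations. This includes special Lagrangians, translators, shrinkers and rotating solutions.

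\begin{theorem}\label{thm-A}
Let $m\geq3$ and $\varepsilon>0$. There are a flat Calabi--Yau torus $X=\C^m/\Gamma$ and a mean curvature flow $(L_t)_{-t_1\leq t<0}$ of compact, connected, embedded, zero-Maslov Lagrangians in $X$, whose Lagrangian angle has oscillation less than $\varepsilon$, with the following properties.
\begin{itemize}
\item[a)] The flow is smooth up to $t=0$ away from the origin.
\item[b)] At the origin it has a blow-up limit $N_t\times\R^{m-2}$, $t<0$. Here $N_t\subset\C^2$ is an ancient flow of properly embedded, exact, almost-calibrated Lagrangians diffeomorphic to $\R^2$, with bounded curvature and entropy $3$.
\item[c)] Neither $N_t$ nor $N_t\times\R^{m-2}$ is a soliton.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm-B}
Let $m\geq2$, let $\Sigma\subset\C^m$ be any of the Joyce--Lee--Tsui translators \eqref{eq-jlt}, and let $\varepsilon>0$. There are a flat Calabi--Yau torus $X$ and a mean curvature flow $(L_t)_{-t_1\leq t<0}$ of compact, connected, embedded, almost-calibrated Lagrangians in $X$, with $\operatorname{osc}_{L_t}\theta<\operatorname{osc}_\Sigma\theta+\varepsilon$, and with the following properties.
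\begin{itemize}
\item[a)] The flow is smooth up to $t=0$ away from the origin, and $C^{-1}|t|^{-2/3}\leq\sup_{L_t}|A|\leq C|t|^{-2/3}$.
\item[b)] Rescale by the curvature at points of maximal curvature, along any sequence of times $t_i\nearrow0$. Then a subsequence converges smoothly to the eternal flow of $\Sigma$, up to translation and dilation.
\item[c)] The tangent flow at the origin is a pair of planes with different Lagrangian angles, meeting along a line.
\end{itemize}
\end{theorem}

Here are the choices of $\sigma$ that we use, with $\nu=|\nabla\sigma|^2$ in each case.

\begin{example}
For $d=1$ and $\sigma=t-y$, the Ansatz is the translator $\Sigma$ moving with unit speed.
\end{example}

\begin{example}
For $d=1$ and $\sigma=t-y(y^2-t)$, it is a translator whose tip lies at $y\approx-|t|^{1/3}$ and has width of order $|t|^{2/3}$. This leads to Theorem \ref{thm-B}.
\end{example}

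\begin{example}\label{ex-two}
For $n=1$ and $d\geq2$, put $q=|y|^2-t$ and $\sigma=t\pm y_1q-3Rq^2$. At $t=0$ the two fronts $\{\sigma=0\}$ are the hypersurfaces $y_1=\pm3R|y|^2$. They have width of order $|y|^2$, and they are moving towards each other. If they share one asymptotic sheet, then a blow-up along the $y_2$-axis contains both. This leads to Theorem \ref{thm-A}.
\end{example}

Lambert--Lotay--Schulze \cite{LLS} and Lotay--Schulze--Sz\'ekelyhidi \cite{LSS} showed that an exact almost-calibrated ancient flow in $\C^2$ of entropy less than $3$ is special Lagrangian, a union of planes, or a translator. Yuan \cite{Yuan} has since classified the embedded translators with a two-plane blow-down, under natural hypotheses. The flow $N_t$ sits exactly at the entropy threshold, and is analogous to the ancient curves that Angenent--You \cite{AY} glued from grim reapers. The content of Theorem \ref{thm-A} is that such a flow arises from a singularity.

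Finite-time singularities of almost-calibrated flows with special Lagrangian models were constructed by Neves \cite{Neves07}, Sz\'ekelyhidi \cite{Sz} and Stolarski--Su \cite{SS}. Among the non-flat translators in \cite{SW}, only the symmetric Joyce--Lee--Tsui examples are both smooth and of bounded Lagrangian angle, as a blow-up limit must be. Han--Li--Sun \cite{HLS} gave a condition under which the Joyce--Lee--Tsui translators cannot occur. Joyce \cite[Conjecture 3.33]{Joyce} predicted that they do occur, for immersed flows whose Floer cohomology is obstructed. Accordingly, tangent flows as in Theorem \ref{thm-B} c) were expected to require self-intersections, and Sz\'ekelyhidi \cite{Sz} proved this for nondegenerate singularities in $\C^2$. Theorem \ref{thm-B} shows that the expectation is false for general singularities, already when $m=2$.

We do not claim that either type of singularity is stable. The base points in Theorem \ref{thm-A} are not chosen to maximise the curvature, so that theorem does not contradict the weaker conjecture that \emph{some} blow-up limit is a soliton. We also leave open whether it holds for $m=2$.

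\subsection*{Derivation of the Ansatz}

Far behind its tip, a Joyce--Lee--Tsui translator looks like the product of a line with an expander, whose age $\sigma$ is linear in $y$. Ansatz \ref{ans} allows an arbitrary age function while remaining exactly Lagrangian, and it nearly solves the flow when $\nu=|\nabla\sigma|^2$ and $\nabla^2\sigma$ is small (Section \ref{sec-3}). The front $\{\sigma=0\}$ has speed about $1/|\nabla\sigma|$, so a singularity forms when it reaches a critical point of $\sigma$. We build a compact approximate flow in Section \ref{sec-4}, correct it in Section \ref{sec-5}, and identify the blow-up limits in Section \ref{sec-6}.

Letting a translating tip be driven by a high-order mode of the heat equation is an idea from the degenerate neckpinches of Angenent--Vel\'azquez \cite{AV}. The division of the linear problem into two regions is in the spirit of the inner--outer gluing method of \cite{DPW}.

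\section{Preliminaries}

Let $m=n+d$, and write points of $\C^m$ as $(z,y+i\eta)$ with $z\in\C^n$ and $y,\eta\in\R^d$. We use the standard Calabi--Yau structure, with $\omega(a,b)=\langle Ja,b\rangle$, so that $H=J\nabla\theta$. The constants $c,C$ and those implied by $\lesssim$ and $\approx$ depend only on $m$, the profiles, and the number of derivatives involved. Fix a smooth function $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

\subsection{The Joyce--Lee--Tsui Translators}\label{sec-jlt}

Given $a_1,\dots,a_n>0$, let
\[ \kappa(s):=|s|\Big(e^{s^2}\prod_k(1+a_ks^2)-1\Big)^{-1/2}. \]
This function is smooth and positive, and its derivatives of all orders are bounded by polynomials times $e^{-s^2/2}$. The associated \emph{profile} is
\[ w_k=(a_k^{-1}+s^2)^{1/2}e^{i\phi_k},\qquad \phi_k=-\int_s^\infty\frac{\kappa}{|w_k|^2},\qquad \vartheta=\int_s^\infty\kappa,\qquad \gamma=\frac12\int_s^\infty \tilde s^2\kappa(\tilde s)\,d\tilde s. \]
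We use the following facts from \cite[Theorems C, D and Corollary I]{JLT}. The map $(\xi,s)\mapsto\big(\xi w(s),\tfrac12(s^2-|\xi|^2)-i\vartheta(s)\big)$ is a proper Lagrangian embedding of $\R^{n+1}$. Its image
\begin{equation}\label{eq-jlt}
\Sigma=\big\{\big(\xi w(s),\ \tfrac12(s^2-|\xi|^2)-i\vartheta(s)\big):\xi\in\R^n,\ s\in\R\big\}\subset\C^n\times\C
\end{equation}
has Lagrangian angle $\vartheta(s)$ and satisfies $H=e^\perp$, where $e=\partial/\partial y$. For $\sigma>0$, the set $\{\xi w(s):|\xi|^2=2\sigma\}$ is an embedded expander, also with angle $\vartheta(s)$. Finally, $-\pi<\phi_k(-\infty)<0$ and $\vartheta(-\infty)=\pi+\sum_k\phi_k(-\infty)\in(0,\pi)$.

In particular the planes $\ell^\pm:=\operatorname{diag}(e^{i\phi_k(\pm\infty)})\R^n$ are transverse, and $\ell^+=\R^n$. If $n=1$ then $\ell^-=e^{i\vartheta(-\infty)}\R$, and $\vartheta(-\infty)$ decreases strictly to $0$ as $a_1\to\infty$.

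\subsection{Hamiltonian Families}

A family $\iota_t$ of zero-Maslov Lagrangian immersions of $M$ has \emph{Hamiltonian} $h$ if $\iota^*\omega=dh\wedge dt$ on $M\times I$. Equivalently, its normal velocity is $J\nabla h$. We call $E:=\theta-h$ its \emph{error}; if $E=0$ the family is a mean curvature flow. For the graph of $dF$ over a plane, $h=\partial_tF$. We parametrise so that $\partial_t\iota$ is normal, and write $\cL:=\partial_t-\Delta$ on $M\times I$.

We say that a family has \emph{bounded geometry at scale $\rho$} at a point if, after dilating space by $\rho^{-1}$ and time by $\rho^{-2}$, its local graph function over the tangent plane has bounded derivatives of all orders there. A function is \emph{$O(\epsilon)$ at scale $\rho$} if it and its derivatives are $\lesssim\epsilon$ in these coordinates.

\begin{lemma}\label{lem-chart}
Each function $u$ on $M\times I$ with $|A||\nabla u|$ and $|\nabla^2u|$ small determines a normal field $Y=J\nabla u+O(|A||\nabla u|^2)$ such that $\iota+Y$ is a Hamiltonian family with error
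\[ E-\cL u+\mathcal Q(u). \]
Here $\mathcal Q$ is a smooth function of $(\nabla u,\nabla^2u)$ vanishing to second order. It is invariant under parabolic dilations, and its coefficients are controlled by the local geometry of $\iota$.
\end{lemma}

\begin{proof}
The one-form $\alpha:=-\omega(Y,d\iota)-\frac12\omega(Y,dY)$ on $M\times I$ satisfies $(\iota+Y)^*\omega=\iota^*\omega-d\alpha$. Normal spaces are Lagrangian, so only the tangential part of $dY$ contributes to $\alpha$, and this part is linear and algebraic in $Y$. Hence $\alpha|_M=-\langle JY,\cdot\rangle+O(|A||Y|^2)$ is algebraic in $Y$, and we define $Y$ by $\alpha|_M=d_Mu$. The coefficient $\alpha_t$ of $dt$ is quadratic in $Y$, with coefficients given by $\nabla^2h$. It follows that $\iota+Y$ is Lagrangian with Hamiltonian $h+\partial_tu-\alpha_t$. The first variation of $\theta$ in the direction $J\nabla u$ is $\Delta u$.
\end{proof}

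\section{Modulated Translators}\label{sec-3}

\subsection{Frozen Data}

Call $(\sigma,\nu)$ \emph{frozen} if $\sigma=t+\langle a,y\rangle+\mathrm{const}$ and $\nu=|a|^2$ for some $a\in\R^d$.

\begin{proposition}\label{prop-ansatz}
Wherever Ansatz \ref{ans} is a family of immersions, it is Lagrangian with Hamiltonian $h=\vartheta\,\partial_t\sigma+\gamma\,\partial_t\nu$. For frozen data with $\nu>0$ or $\sigma>0$, it is a smooth mean curvature flow with $\theta=h=\vartheta(s)$.
\end{proposition}

\begin{proof}
Since $\operatorname{Im}(\overline{w_k}w_k')=\kappa$ for every $k$, the factor $\C^n$ contributes
\[ \kappa\,d(\tfrac12|\xi|^2)\wedge ds=\kappa\,(d\sigma+\tfrac12s^2d\nu)\wedge ds=-(\vartheta'd\sigma+\gamma'd\nu)\wedge ds \]
to the pullback of $\omega$. The factor $\C^d$ contributes
\[ (\vartheta'd_y\sigma+\gamma'd_y\nu)\wedge ds+(\vartheta\,d_y\partial_t\sigma+\gamma\,d_y\partial_t\nu)\wedge dt. \]
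The sum is $dh\wedge dt$. For frozen data with $a\neq0$ we obtain a rotated, translating copy of $|a|\Sigma\times\R^{d-1}$. For $a=0$ we obtain the product of the expander with $\R^d$.
\end{proof}

\subsection{The Ends}

Fix a large $s_0$. We call the parts $\{\pm s\geq s_0\}$ of the Ansatz its \emph{ends}. Let $x$ denote the standard coordinates on $\ell^\pm$, and put $\rho_0^2:=\nu+|\sigma|$.

\begin{lemma}\label{lem-ends}
Where $\nu>0$ or $\sigma>0$, each end is the graph over a region of $\ell^\pm\times\R^d$ of the differential of
\[ F=\vartheta(\pm\infty)\sigma+\gamma(\pm\infty)\nu+G_\pm(x,\sigma,\nu), \]
and $h=\partial_tF$. The region contains every point with $|x|^2\geq C(2\sigma+\nu s_0^2)$. The function $G_\pm$ depends only on the profile, and
\begin{equation}\label{eq-G}
|\partial_x^a\partial_\sigma^b\partial_\nu^{b'}G_\pm|\lesssim\rho_0^{2-a-2b-2b'}e^{-s^2/5}.
\end{equation}
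\end{lemma}

\begin{proof}
Put $\delta_k(s):=\phi_k(s)-\phi_k(\pm\infty)$. The projection of $\xi w(s)$ to $\ell^\pm$ has coordinates $x_k=\xi_k|w_k|\cos\delta_k$, so the constraint reads
\[ \mathcal F:=\sum_k\frac{x_k^2}{|w_k|^2\cos^2\delta_k}-2\sigma-\nu s^2=0. \]
For $|s|\geq s_0$ the function $\mathcal F$ decreases in $|s|$, with $|\partial_s\mathcal F|\gtrsim|x|^2|s|^{-3}+\nu|s|$, and it is negative for large $|s|$. So the constraint determines $s=s(x,\sigma,\nu)$ wherever $\mathcal F|_{s=\pm s_0}\geq0$. Let $G_\pm$ be the value at this $s$ of
\[ \mathcal S:=\tfrac12\sum_kx_k^2\tan\delta_k(s)+(\vartheta(s)-\vartheta(\pm\infty))\sigma+(\gamma(s)-\gamma(\pm\infty))\nu. \]
As $\partial_s\mathcal S=\frac12\kappa\mathcal F$, the first derivatives of $G_\pm$ are those of $\mathcal S$ at fixed $s$. This proves the graph description and the formula for $h$.

By homogeneity, it suffices to prove \eqref{eq-G} when $\rho_0=1$. The constraint then gives $|x|\lesssim s^2$ and $|x|^2+\nu s^2\gtrsim1$. Hence $|\partial_s\mathcal F|\gtrsim|s|^{-3}$, and all derivatives of $s(x,\sigma,\nu)$ are bounded by polynomials in $s$. All derivatives of $\mathcal S$ are $O(e^{-s^2/4})$, and \eqref{eq-G} follows.
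\end{proof}

Note that $\partial_{x_k}G_\pm=x_k\tan\delta_k$, so on the ends $z$ lies in a thin cone about $\ell^\pm$.

\begin{lemma}\label{lem-slow}
Suppose that at some $(y,t)$ we have $\nu=|\nabla\sigma|^2$, and $\nu>0$ or $\sigma>0$. Suppose that $(\sigma,\nu)/\rho_0^2$ differs there from frozen data by $O(\epsilon)$ at scale $\rho_0$, with $\epsilon$ small. Then at every point over $(y,t)$, the Ansatz is a family of immersions with bounded geometry at scale $\rho_0$, and $E=O(\epsilon)$ at that scale.
\end{lemma}

\begin{proof}
Dilate so that $\rho_0=1$. On $\{|s|\leq s_0\}$, the frozen data and the parameters $(\xi,s)$ range over a compact set. The frozen constraint is regular, because $\xi$ and $a$ do not vanish together, and the frozen map is an immersion. So the jets of the Ansatz and of $h$ differ from the frozen ones by $O(\epsilon)$, and the frozen jets are bounded. On the ends the same holds by \eqref{eq-G} and the chain rule. The frozen error is zero.
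\end{proof}

\section{The Approximate Flow}\label{sec-4}

We treat both theorems together.
\begin{itemize}
\item \emph{Case I} (Theorem \ref{thm-A}): $n=1$ and $d=m-1\geq2$. We use two profiles, indexed by $j=1,2$, and a large constant $R$.
\item \emph{Case II} (Theorem \ref{thm-B}): $n=m-1$ and $d=1$. We use the profile of $\Sigma$, indexed by $j=1$, and put $R=0$.
\end{itemize}
For the $j$th profile write $\theta_j=\vartheta(-\infty)$, $\gamma_j=\gamma(-\infty)$ and $\ell_j=\ell^-$. Put $\theta_0=0$ and $\ell_0=\R^n$. In Case I we choose $0<\theta_1<\theta_2<\varepsilon/2$. The planes $\ell_j$ are then pairwise transverse.

A constant $\mu>0$ will be taken small in terms of $R$, and in particular $R\mu\leq1$. We write $o(1)$ for a quantity which is as small as we wish once $R$ is large (in Case I) and $\mu$ is small. Put $e_R:=e^{-cR}$ in Case I and $e_R:=0$ in Case II. Throughout, $-\mu^4\leq t<0$.

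\subsection{The Age Functions}

Fix a smooth nondecreasing function $\hat q$ with $\hat q(x)=x$ for $x\leq1$ and $\hat q=2$ for $x\geq3$. Fix a smooth convex function $\hat Q$ which vanishes on $[0,2]$ and equals $x^2-\mathrm{const}$ for $x\geq3$. Define
\begin{gather*}
q:=\mu^2\hat q\Big(\frac{|y|^2-t}{\mu^2}\Big),\qquad Q:=\mu^3\hat Q\Big(\frac{|y|}\mu\Big),\\
\sigma_j:=t+(-1)^jy_1q-\frac Q{\theta_j}-3Rq^2,\qquad \nu_j:=\zeta\Big(\frac y\mu\Big)|\nabla\sigma_j|^2.
\end{gather*}
Here $\zeta\geq 0$ is a fixed compactly supported function equal to $1$ on a ball containing the compact sets $\{\hat\sigma_j\geq-1\}$, where
\[ \hat\sigma_j(\hat y):=(-1)^j\hat y_1\hat q(|\hat y|^2)-\hat Q(|\hat y|)/\theta_j. \]
Note that $\mu^{-3}\sigma_j(\mu\hat y,t)=\hat\sigma_j(\hat y)+o(1)$ in $C^1$. The role of $Q$ is to make the regions $\{\sigma_j\geq0\}$ compact. Finally, put $D:=Rq^2$ in Case I and $D:=q^{15/8}$ in Case II, and let $U_j:=\{\sigma_j\geq-2D\}$.

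\begin{lemma}\label{lem-data}
\begin{itemize}
\item[a)] For $|y|\lesssim\mu$, we have $|\nabla^a\partial_t^b(\sigma_j-t)|\lesssim q^{(3-a-2b)/2}$ and $|\nabla^a\partial_t^b\nu_j|\lesssim q^{(4-a-2b)/2}$.
\item[b)] $|\nabla\sigma_j|\gtrsim q$ wherever $\sigma_j\leq\mu^3$.
\item[c)] On $U_j$ we have $\zeta=1$, $|t|\lesssim q^{3/2}$, and $\nu_j+|\sigma_j|\approx q^2+|\sigma_j|\lesssim q^{3/2}$.
\item[d)] In Case I, $U_1\cap U_2=\emptyset$. On $U_j$ we have $(-1)^jy_1>0$ and $\sigma_j=\max(\sigma_1,\sigma_2)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part a) is immediate. For $|y|\leq2\mu$ we have $(-1)^j\partial_1\sigma_j=q+y_1\partial_1q+o(q)\geq q/2$. A critical point of $\hat\sigma_j$ with $|\hat y|\geq2$ satisfies $\hat y=(-1)^j|\hat y|e_1$ and $\hat Q'=2\theta_j$. By convexity $\hat Q\leq2\theta_j(|\hat y|-2)$ there, so $\hat\sigma_j\geq4$. Since $|\nabla\hat\sigma_j|\to\infty$ at infinity, b) follows. Part c) follows from a), b) and $D=o(q^{3/2})$. Part d) follows from $\sigma_j\leq(-1)^jy_1q-3D$ and $\sigma_1+\sigma_2\leq-6D$.
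\end{proof}

\subsection{Construction}

Put $f_0:=0$ and $f_j:=\theta_j\sigma_j+\gamma_j\nu_j$. The \emph{sheets} are
\[ S_j:=\ell_j\times\{y+i\nabla f_j\},\qquad\text{with Hamiltonian }\partial_tf_j. \]
They are graphs over the planes $\Pi_j:=\ell_j\times\R^d$. Let $r^2:=|z|^2+|y|^2-t$.

\medskip\noindent\emph{Step 1: gluing.} Over $U_j$, replace $S_0\cup S_j$ by $\Lambda_t(\sigma_j,\nu_j)$, formed with the $j$th profile. On its ends, replace $G_\pm$ by
\[ \chi(-\sigma_j/D)\,\chi(|x|^2/q)\,G_\pm. \]
The constraint gives $s^2\geq-2\sigma_j/\nu_j$ and $|z|^2\lesssim(1+s^2)(2\sigma_j+\nu_js^2)$. Hence, by Lemma \ref{lem-data},
\begin{equation}\label{eq-slarge}
s^2\gtrsim D/q^2\quad\text{if }\sigma_j\leq-D,\qquad\qquad s^2\gtrsim q^{-1/2}\quad\text{if }|z|^2\gtrsim q.
\end{equation}
So the cutoffs act only far out on the ends. By Lemma \ref{lem-ends}, the result joins smoothly to the sheets. The \emph{$j$th neck} consists of the part $\{|s|\leq s_0\}$ together with the support of the cutoff on the ends. On the necks, $r^2\approx q$.

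\medskip\noindent\emph{Step 2: improving the sheets.} Give $z,y$ degree $1$ and $t$ degree $2$. Let $P=P_3+P_4$ be a real polynomial in $(z,\bar z,y,t)$, with parts of degrees $3$ and $4$, which vanishes to second order on $\{z=0\}$. For each $t$, let $\Phi_t$ be the time-one map of the vector field $J\nabla\big(\chi((|z|^2+|y|^2)/\mu^2)P\big)$. We apply $\Phi_t$ to the family of Step 1.

Near the origin, $f_j-\theta_jt$ is a polynomial with no terms of degree less than $3$. By the Hamilton--Jacobi equation, $\Phi_t(S_j)$ is there the graph of $dF_j$, where $F_j=f_j+P|_{\Pi_j}+O(r^4)$ and the quartic part of the remainder does not involve $P_4$. The error of this graph is
\[ (\Delta-\partial_t)(F_j-\theta_jt)+O(r^3). \]
A polynomial solution of the heat equation which is divisible by $x_1^2$ vanishes, as one sees from the lowest power of $x_1$. So $\Delta-\partial_t$ maps the multiples of $x_1^2$ of degree $k$ bijectively to the polynomials of degree $k-2$.

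Moreover, a multiple of $x_1^2$ on $\Pi_j$ extends to a polynomial that vanishes on the other planes and to second order on $\{z=0\}$. In Case II, compose it with the projection to $\Pi_j$ along the other plane. In Case I, replace $x_1^2$ by a product of linear forms defining the other two lines. We may therefore choose $P_3$, and then $P_4$, so that every sheet has error $O(r^3)$ at the origin.

The coefficients of $P_3$ are $O(1)$, and those of $P_4$ are $O(1+R)$. The map $\Phi_t$ preserves $y$, changes $z$ by $O(r|z|)$, and changes $\eta$ by $O(|z|^2)$. At any scale $\lesssim r$, it differs from a translation by $O(r)$, and its Hamiltonian is $O(r)$.

\medskip\noindent\emph{Step 3: closing up.} For $|y|\geq C\mu$ and $j\geq1$, the graph of $\nabla f_j$ is a fixed affine plane parallel to $(1-2i\mu)\R^d$. In Case I these two planes are distinct. Let $\Gamma'\subset\C^n$ be the lattice generated by a basis of $\ell_0$ and a basis of $\ell_1$. In Case I, choose the two generators so that their sum spans $\ell_2$. The $\ell_j$ then project to embedded tori in $\C^n/\Gamma'$ which meet pairwise only at $0$.

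Let $\Gamma$ be a large multiple of $\Gamma'\times(\mathbb Z^d+(1-2i\mu)\mathbb Z^d)$. Closing up the flat parts of the sheets in $X:=\C^m/\Gamma$ creates no new intersections. We obtain a Hamiltonian family $\iota_t:M\to X$ of zero-Maslov Lagrangian immersions of a compact connected manifold.

\subsection{Estimates}

Call $\{r\leq\mu/2\}$ the \emph{inner region}. There $q=|y|^2-t$ and $Q=0$, and no formula involves $\mu$. On this region define
\[ \sigma:=\max_j\sigma_j,\qquad\rho^2:=r^4+|\sigma|. \]
Then $r^2\leq\rho\lesssim r$. By Lemma \ref{lem-data} a), $r$ and $\rho$ change only by bounded factors over distances $c\rho$ and times $c\rho^2$.

\begin{proposition}\label{prop-est}
\begin{itemize}
\item[a)] On the inner region, $\iota$ has bounded geometry at scale $\rho$. In particular each point has a graphical parabolic neighbourhood of radius $c\rho$.
\item[b)] On the inner region and at scale $\rho$, we have $E=O(C_Rr^3)$ off the necks, and $E=O(r+e_R1_{\{\sigma\leq-D\}})$ on the necks. Here $C_R$ depends on $R$.
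\item[c)] Away from the origin, $\iota$ extends smoothly to $t=0$. Everywhere, $|E|\lesssim\mu+e_R$ and $-o(1)\leq\theta\leq\max_j\theta_j+o(1)$.
\end{itemize}
\end{proposition}

\begin{proof}
On the $j$th neck, $q\lesssim\rho_0\lesssim q^{3/4}$ by Lemma \ref{lem-data} c), and $\rho_0\approx\rho$ in the inner region. By Lemma \ref{lem-data} a) and b), Lemma \ref{lem-slow} applies with $\epsilon=q^{1/2}$.

Both cutoffs have bounded derivatives at scale $\rho_0$, since $\rho_0^2\approx D$ where the first one varies. So by \eqref{eq-G} they change $F/\rho_0^2$ by $O(e^{-s^2/5})$ at that scale. By \eqref{eq-slarge}, this is $O(q^{1/2}+e_R1_{\{\sigma_j\leq-D\}})$. The map $\Phi_t$ contributes a further $O(r)$.

Off the necks, the family consists of the sheets $\Phi_t(S_j)$. These are smooth up to $t=0$, and have error $O(\mu)$ everywhere. In the inner region they have bounded geometry at scale $r$, and error $O(C_Rr^3)$ by Step 2.

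For the smoothness in c), note that the necks stay away from points with $y=0$, $z\neq0$ as $t\to0$, and that $q>0$ when $y\neq0$. The bound on $\theta$ follows from $0\leq\vartheta\leq\theta_j$.
\end{proof}

\begin{proposition}\label{prop-emb}
The maps $\iota_t$ are embeddings for $t<0$, and so is their limit at $t=0$ away from the origin. Two points of the inner region whose images at time $t$ are within $cr^2$ of each other lie in a common graphical neighbourhood.
\end{proposition}

\begin{proof}
As $\Phi_t$ is uniformly bi-Lipschitz, we may consider the family of Step 1. Where $|z|^2\geq Cq$ there are only sheets, and distinct sheets are $\gtrsim|z|$ apart. Elsewhere in the inner region $r^2\approx q$, so it suffices to separate points by $cq$.

By Lemma \ref{lem-data} a), \eqref{eq-G} and \eqref{eq-slarge}, the glued piece over $U_j$ satisfies
\begin{equation}\label{eq-eta}
\eta=\vartheta(s)\nabla\sigma_j+o(q),\qquad0\leq\vartheta(s)\leq\theta_j.
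\end{equation}
Likewise $\eta=\theta_j\nabla\sigma_j+o(q)$ on $S_j$, and $\eta=0$ on $S_0$. Off $U_j$, the sheets $S_0$ and $S_j$ are thus $\gtrsim q$ apart, by Lemma \ref{lem-data} b).

In Case I we have everywhere
\[ \theta_2\partial_1\sigma_2-\theta_1\partial_1\sigma_1=(\theta_1+\theta_2)\partial_1(y_1q)+o(q)\gtrsim q, \]
which separates $S_1$ from $S_2$. On $U_1$ we have $y_1<0$, so $\partial_1Q\leq0$ and $\theta_2\partial_1\sigma_2\gtrsim q$. Interpolating gives $\theta_2\partial_1\sigma_2-\vartheta\,\partial_1\sigma_1\gtrsim q$ for all $\vartheta\in[0,\theta_1]$. This separates $S_2$ from the piece over $U_1$. The same argument separates $S_1$ from the piece over $U_2$.

It remains to consider two points of the piece over $U_j$. Suppose first that $\sigma_j\leq\mu^3$, which includes the inner region. If their images are within $cq$, then \eqref{eq-eta} and Lemma \ref{lem-data} b) show that their values of $\vartheta(s)$ are close. Since $\vartheta$ is strictly monotone, there are two possibilities. Either both points lie on the same end, which is a graph. Or their values of $s$ are bounded and close, and then their values of $\xi/\rho_0$ are close as well. In both cases they lie in a common graphical neighbourhood.

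If $\sigma_j>\mu^3$, then $\xi\neq0$, so $z\neq0$. Where the cutoff equals $1$, the argument of any nonzero $z_k$ modulo $\pi$ determines $s$, and then $z$ determines $\xi$. The remaining points lie far out on the two ends, which are graphs in disjoint thin cones.
\end{proof}

\section{Correction to a Mean Curvature Flow}\label{sec-5}

\subsection{Weighted Spaces}

Fix a smooth function $\Psi>0$ on $\R$ with $\Psi'>0$, such that $\Psi(\vs)=|\vs|^{-1}$ for $\vs\leq-2$ and $\Psi(\vs)=\vs^{1/2}$ for $\vs\geq1$. Let $\beta:=0$ in Case I and $\beta:=1/4$ in Case II. On the inner region put $\vs:=\sigma/r^4$ and
\[ b:=r^{9/2}+r^{4+\beta}\Psi(\vs),\qquad B:=b/\rho^2,\qquad W:=r^{5/2}+r^\beta\Psi'(\vs). \]
These weights change by bounded factors on graphical neighbourhoods. We have $\rho^2=r^4(1+|\vs|)\lesssim r^2$, $\Psi'\approx\Psi/(1+|\vs|)$ and $(1+|\vs|)^{-2}\lesssim\Psi'\lesssim1$. Therefore
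\begin{equation}\label{eq-weights}
W\lesssim B\lesssim 1,\qquad B^2\lesssim W,\qquad\rho B\lesssim r^2,\qquad B\lesssim r^\beta.
\end{equation}

Using one cutoff, interpolate $W$ and $B$ linearly to the constant $1$ between $r=\mu/4$ and $r=\mu/2$, and extend them by $1$ to all of $M$. The first two statements of \eqref{eq-weights} persist.

Let $\hat\rho:=\min(\rho,\rho_*)$ on the inner region and $\hat\rho:=\rho_*$ elsewhere, where $\rho_*<\mu^2/64$. The complement of $\{r<\mu/8\}$ is compact and smooth up to $t=0$. So for small $\rho_*$, the geometry is bounded and the weights vary by bounded factors at scale $\hat\rho$ everywhere. We may also assume that the last statement of Proposition \ref{prop-emb} holds on this complement, with $\rho_*$ in place of $cr^2$.

We work on $M\times[-t_0,0)$, where $t_0$ is the last constant to be chosen. Let $\|\cdot\|_{k;p}$ be the parabolic $C^{k,1/2}$ norm on the graphical neighbourhood of $p$ of radius $c\hat\rho(p)$, dilated to unit size. Define Banach spaces $\cX$ and $\cY$ by
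\[ \|u\|_\cX:=\sup_p\frac{\|u\|_{2;p}}{\hat\rho^2B(p)},\qquad\|f\|_\cY:=\sup_p\frac{\|f\|_{0;p}}{W(p)}. \]

\begin{lemma}\label{lem-error}
There is $\delta=o(1)$ such that $E=O(\delta W)$ at scale $\rho$ on the inner region, and $\|E\|_\cY\lesssim\delta$ for small $\rho_*$.
\end{lemma}

\begin{proof}
We use Proposition \ref{prop-est}. Off the necks, $C_Rr^3\lesssim C_Rr^{1/2}W$. On the necks, $\vs\lesssim r^{-1}$, while $\vs\geq-2R$ in Case I and $\vs\geq-2r^{-1/4}$ in Case II.

In Case I this gives $W\gtrsim\min(r^{1/2},R^{-2})$, and $W\gtrsim R^{-2}$ where $\sigma\leq-D$. In Case II it gives $W\gtrsim r^{3/4}$. Outside the inner region $W=1$, and $\|E\|_{0;p}\lesssim\mu+e_R$ for small $\rho_*$. So we may take $\delta=R^2e_R+C_R\mu^{1/4}$, after enlarging $C_R$.
\end{proof}

\subsection{The Linearised Equation}

We do not prescribe initial data. This freedom is used to make the solution vanish to high order at the singular point.

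\begin{proposition}\label{prop-linear}
There is a constant $C_1$, depending only on $m$ and the profiles, with the following property. If $R$ is large (in Case I), and $\mu$, $\rho_*$, $t_0$ are successively chosen small, then $\cL:\cX\to\cY$ has a linear right inverse $\mathcal G$ with $\|\mathcal G\|\leq C_1$.
\end{proposition}

\begin{proof}
Put $\tau:=|t|/r^2$ on the inner region. We use two large constants $S$ and $K$, chosen in this order and before $R$ and $\mu$. From Step 3 on, implied constants may depend on $S$, but never on $K$. Let $\|f\|_\cY=1$.

\medskip\noindent\emph{Step 1: the parabolic region.} On $\{\tau\geq K^{-3}/8\}$ we have $r^2\leq8K^3t_0$. For small $t_0$ this region misses the necks, by Lemma \ref{lem-data} c), so it consists of graphs over the planes $\Pi_j$. There $\hat\rho^2\approx|t|$, $W\approx r^{5/2}$ and $b\approx r^{9/2}$. In the graph coordinates, $\cL$ differs from the flat heat operator by terms whose coefficients are $O(r)$ at scale $\hat\rho$.

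Regard $f':=\chi(K^{-3}/\tau)f$ as a function on each $\Pi_j\times[-t_0,0)$. Let $\mathsf k$ be the heat kernel on $\R^m$, extended by zero to negative times. For spacetime points $p$ and $p'$, let $T(p,p')$ be the Taylor polynomial of $\mathsf k(p-p')$ at $p=0$, of parabolic degree $4$. It solves the heat equation in $p$. Define
\[ v_j(p):=\int\big(\mathsf k(p-p')-T(p,p')\big)f'(p')\,dp'. \]
Write $r'$ for the parabolic norm of $p'$. On $\{r'\geq4r\}$ the bracket is $O(r^5r'^{-m-5})$, so this region contributes $\lesssim r^5\int_r^\infty r'^{-3/2}dr'\lesssim r^{9/2}$. On $\{r'\leq4r\}$ the kernel $\mathsf k$ contributes $\lesssim r^{9/2}$. There, the terms of $T$ of degree $k\leq4$ contribute $\lesssim r^k\int_0^{4r}r'^{7/2-k}dr'\lesssim r^{9/2}$.

So $v_j$ solves the flat equation with source $f'$, and $|v_j|\lesssim r^{9/2}$. Its initial value is a polynomial of degree at most $4$ obeying this bound, so the derivatives of the initial value obey the corresponding scaled bounds. Let $v:=\chi(K^{-3}/2\tau)v_j$ on the $j$th sheet. The Schauder estimates give $\|v\|_\cX\lesssim K^C$ and
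\[ \cL v=f-g+e,\qquad\|g\|_\cY\lesssim K^C,\qquad\|e\|_\cY\lesssim K^Ct_0^{1/2}. \]
Here $e$ comes from the difference between the two operators, and $g$ vanishes on $\{\tau\geq K^{-3}\}$.

\medskip\noindent\emph{Step 2: a barrier.} Let $V:=K^7r^{-2}\chi(K^{-2}/\tau)$, extended by zero. On $\{r\leq\mu/4\}$ consider
\[ b_0:=r^{9/2}e^{-K^3\tau},\qquad b_j:=r^{4+\beta}\Psi_S(\vs_j),\qquad\text{where }\Psi_S(\vs):=\Psi(\vs/S),\quad\vs_j:=\sigma_j/r^4. \]
These are restrictions of ambient functions. For such a function $\varphi$, with $\mathrm D$ denoting the ambient derivative,
\begin{equation}\label{eq-ambient}
\cL\varphi\geq\partial_t\varphi-m|\mathrm D^2\varphi|-|\mathrm D\varphi||\nabla E|,\qquad|\nabla E|\lesssim\delta W/\rho.
\end{equation}

We have $\partial_t\tau=-(1-\tau)/r^2$ and $|\mathrm D^k\tau|\lesssim\tau r^{-k}$. Hence
\[ \partial_tb_0-m|\mathrm D^2b_0|\geq\frac{b_0}{r^2}\big(K^3(1-\tau)-C(1+K^3\tau)^2\big). \]
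For large $K$ the bracket is at least $1$ where $\tau\leq K^{-2}$. Elsewhere it is at least $-CK^6$, while $V=K^7r^{-2}$. Since $\rho\geq r^2$, we also have
\[ |\mathrm Db_0||\nabla E|\lesssim K^3b_0r^{-3}W\leq K^3r^{3/2}\big(b_0r^{-2}+r^\beta\Psi'(\vs)\big). \]

For $j\geq1$, Lemma \ref{lem-data} a) gives $r^2|\vs_j|\lesssim\tau+r$, and
\[ r^4\partial_t\vs_j=1+O(\tau+r),\qquad|\mathrm D\vs_j|\lesssim r^{-2}+|\vs_j|r^{-1},\qquad|\mathrm D^2\vs_j|\lesssim r^{-3}+|\vs_j|r^{-2}. \]
Uniformly in $S$, we have $\Psi_S\approx(S+|\vs|)\Psi_S'$ and $|\Psi_S''|\lesssim\Psi_S'/(S+|\vs|)$. It follows that
\[ \partial_tb_j-m|\mathrm D^2b_j|\geq r^\beta\Psi_S'(\vs_j)\big(1-C(S^{-1}+\tau+r+Sr^2)\big). \]
For large $S$ and $K$ and small $\mu$, the bracket is at least $\frac12$ where $\tau\leq K^{-2}$. Elsewhere it is at least $-C$, while $r^2|\vs_j|\approx\tau$ gives $Vb_j\gtrsim K^5r^\beta\Psi_S'(\vs_j)$. Finally, $|\sigma_j|\lesssim\rho^2+r^3$, so
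\[ |\mathrm Db_j|\lesssim r^\beta\Psi_S'(\vs_j)\big(r^2+Sr^3+|\sigma_j|/r\big)\lesssim r^\beta\Psi_S'(\vs_j)\,\rho. \]
Thus $|\mathrm Db_j||\nabla E|\lesssim\delta r^\beta\Psi_S'(\vs_j)$.

Let $\mathbf b:=b_0+\sum_{j\geq1}b_j$. For small $\delta$ and $\mu$, these estimates and \eqref{eq-ambient} give
\[ (\cL+V)\mathbf b\geq c_S\big(b_0r^{-2}+r^\beta\Psi'(\vs)\big),\qquad c_S>0. \]

\medskip\noindent\emph{Step 3: the remaining region.} The right-hand side above is positive, and is $\gtrsim W$ where $\tau\leq K^{-3}$. Also $\mathbf b\lesssim b$, because $\Psi$ is increasing.

Solve $(\cL+V)w=g$ on $M\times[-t_0,0)$ with zero initial data. The maximum principle gives $|w|\lesssim t_0\|g\|_\cY$ on $M$. For small $t_0$ this is $\lesssim\|g\|_\cY\mathbf b$ on $\{r=\mu/4\}$. So the maximum principle also gives
\[ |w|\lesssim\|g\|_\cY\,\mathbf b\qquad\text{on }\{r\leq\mu/4\}. \]
Where $\hat\rho=\rho_*$, the weight $B$ has a positive lower bound independent of $t_0$. The two estimates together therefore give $|w|\lesssim\|g\|_\cY\,\hat\rho^2B$ everywhere, for small $t_0$.

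On $\{\tau\geq K^{-2}/4\}$ we have $g=0$ and, for small $t_0$,
\[ \mathbf b\lesssim e^{-K/4}r^{9/2}+K^2r^6\lesssim e^{-K/4}r^{9/2}. \]
This set contains the graphical neighbourhoods of the points of $\operatorname{supp}V$. The local H\"older estimate for $\cL w=-Vw$ then gives $\|Vw\|_\cY\lesssim K^Ce^{-K/4}$. The Schauder estimate for $\cL w=g-Vw$, together with $W\lesssim B$, gives $\|w\|_\cX\lesssim K^C$.

We have constructed a linear map $f\mapsto v+w$ of norm $\lesssim K^C$ with
\[ \|\cL(v+w)-f\|_\cY=\|e-Vw\|_\cY\lesssim K^C\big(t_0^{1/2}+e^{-K/4}\big). \]
Fix $K$ large and then $t_0$ small, so that this is at most $\frac12$. A Neumann series gives $\mathcal G$.
\end{proof}

\subsection{The Nonlinear Equation}

\begin{theorem}\label{thm-exist}
For suitable $R,\mu,\rho_*,t_0$, there is a function $u$ with $\|u\|_\cX\lesssim\delta$ whose normal graph $L_t$ over $\iota_t$ is a smooth, embedded, zero-Maslov Lagrangian mean curvature flow for $-t_0/2\leq t<0$. The flow is smooth up to $t=0$ away from the origin, and $-o(1)\leq\theta\leq\max_j\theta_j+o(1)$. Near the singular point,
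\begin{equation}\label{eq-u}
|\nabla^ku|\lesssim\delta\,b\,\rho^{-k}\qquad\text{for all }k\geq0.
\end{equation}
\end{theorem}

\begin{proof}
By Lemma \ref{lem-chart}, it suffices to solve $u=\mathcal G(E+\mathcal Q(u))$. Since $B\lesssim1$ and $B^2\lesssim W$, for small $u,u'\in\cX$ we have
\[ \|\mathcal Q(u)-\mathcal Q(u')\|_\cY\lesssim(\|u\|_\cX+\|u'\|_\cX)\|u-u'\|_\cX. \]
The constant here and the constant $C_1$ do not depend on $R$ or $\mu$. So for small $\delta$, Lemma \ref{lem-error} and the contraction mapping theorem give a solution with $\|u\|_\cX\lesssim\delta$. Interior parabolic regularity gives the smoothness statements and, with the higher-order bounds of Lemma \ref{lem-error}, also \eqref{eq-u}. The angle differs from that of $\iota$ by $O(\delta)$.

The displacement satisfies $|\nabla Y|\lesssim\delta$, so $\iota+Y$ is injective on each graphical neighbourhood. Moreover $|Y|\lesssim\delta\rho_*$ everywhere, and $|Y|\lesssim\delta r^2$ on $\{r\leq\mu/4\}$ by \eqref{eq-weights}. By Proposition \ref{prop-emb} and the choice of $\rho_*$, two points with the same image lie in a common graphical neighbourhood. So $L_t$ is embedded.
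\end{proof}

\section{The Blow-up Limits}\label{sec-6}

Theorem \ref{thm-exist} gives the embeddedness, the angle bounds and the smoothness away from the origin in both main theorems. It remains to identify the limits.

\subsection{Translating Singularities}

\begin{proof}[Proof of Theorem \ref{thm-B}]
We are in Case II. Near the origin $\sigma=t-y(y^2-t)$, which is strictly decreasing in $y$. Let $y(t)\sim-|t|^{1/3}$ be its zero, and put $\lambda(t):=|\partial_y\sigma(y(t),t)|\sim3|t|^{2/3}$.

Rescale by $\lambda(t)^{-1}$ about the point $y(t)e$ at time $t$, and let $t\to0$. In the new coordinates $(y',t')$ we have
\[ \sigma/\lambda^2\to t'-y',\qquad\nu/\lambda^2\to1 \]
smoothly on compact sets. The cutoffs equal $1$ on any compact set once $|t|$ is small, and $\Phi_t$ tends to the identity. So the approximate flow converges to $\Sigma+t'e$. Since $\lambda^2/|t|\to0$, the limit is defined for all $t'\in\R$. By \eqref{eq-u} and $B\lesssim r^{1/4}$, the rescalings of $L_t$ have the same limit. In particular $\sup_{L_t}|A|\gtrsim|t|^{-2/3}$ for small $|t|$.

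Conversely, $|A|\lesssim\rho^{-1}$ near the origin. At each point either $|\sigma|\geq|t|/2$ or $r^3\gtrsim|t|$, so $\rho\gtrsim|t|^{2/3}$. This proves a), after adjusting $C$.

At a point of maximal curvature we must have $\rho\lesssim\lambda$, and so $|y-y(t)|\lesssim\lambda$. Suppose that $|z|/\lambda\to\infty$ along a sequence of such points. Then they lie on the sheets, or on the ends with $|s|\to\infty$. By \eqref{eq-G} and \eqref{eq-u} this gives $\rho|A|\to0$, which is impossible. So these points stay within $O(\lambda)$ of $y(t)e$, and b) follows.

Finally, as $t\to0$ any region $\{r^2\leq C|t|\}$ misses the neck, and on it $L_t$ is a pair of graphs over $\Pi_0$ and $\Pi_1$ whose parabolic rescalings converge to these planes. The planes meet along a line and have angles $0$ and $\theta_1\in(0,\pi)$. This proves c).
\end{proof}

\subsection{A Blow-up Limit which is not a Soliton}

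\begin{proof}[Proof of Theorem \ref{thm-A}]
We are in Case I. Take $\epsilon_i\to0$, and let $p_i$ be the point with $z=0$, $y=\epsilon_ie_2$ and $\eta=0$. Put $\lambda_i:=\epsilon_i^2$, and consider the flows $\lambda_i^{-1}(L_{\lambda_i^2t}-p_i)$ for $t<0$.

\medskip\noindent\emph{Convergence.} In the rescaled coordinates, smoothly on compact sets,
\[ \frac q{\lambda_i}\to1,\qquad\frac{r^2}{\lambda_i}\to1,\qquad\frac{\sigma_j}{\lambda_i^2}\to t+(-1)^jy_1-3R,\qquad\frac{\nu_j}{\lambda_i^2}\to1,\qquad\frac D{\lambda_i^2}\to R. \]
The cutoff $\chi(|x|^2/q)$ tends to $1$, and $\Phi_t$ tends to the identity. So the approximate flow converges to a product $Z_t\times\R^{m-2}$.

The surface $Z_t\subset\C^2$ consists of two Joyce--Lee--Tsui translators moving towards each other with unit speed. Their vertices $\{\xi=0,s=0\}$ lie at $y_1=\pm(|t|+3R)$. Each is cut off at distance between $R$ and $2R$ ahead of its vertex, and they are joined along the sheet $S_0$. Each translator contributes a strip, and the sheets $S_1$ and $S_2$ contribute a half-plane each. These pieces are glued in a chain, so $Z_t\cong\R^2$.

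By \eqref{eq-u}, a subsequence of the rescaled flows converges smoothly to an ancient mean curvature flow $\mathcal N_t$. It is the normal graph over $Z_t\times\R^{m-2}$ of a function $u_\infty$ with
\begin{equation}\label{eq-uinf}
|\nabla^ku_\infty|\lesssim\delta\,\Psi(\vs)(1+|\vs|)^{-k/2},\qquad\vs=t+|y_1|-3R.
\end{equation}
Hence $\mathcal N_t$ is proper and has bounded curvature. It is embedded, by the argument in Theorem \ref{thm-exist}, and it is almost-calibrated. It has bounded area ratios by Huisken's monotonicity formula \cite{Huisken}.

\medskip\noindent\emph{Splitting.} As in \cite{LSS}, we use that coordinate functions solve the heat equation along the flow. For $k\geq2$, the coordinate $\eta_k$ vanishes on $Z_t\times\R^{m-2}$. By \eqref{eq-uinf} it is bounded on $\mathcal N_t$, and it tends to $0$ uniformly on the ball of radius $|t|/2$ about the origin as $t\to-\infty$.

Apply the weighted monotonicity formula \cite[Appendix A]{LSS} to the bounded subsolution $\eta_k^2$. It bounds the value of $\eta_k^2$ at any point of the flow by the integral of $\eta_k^2$ over $\mathcal N_t$ against the backward heat kernel centred at that point, for every earlier $t$. This integral tends to $0$ as $t\to-\infty$. So $\eta_k\equiv0$.

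Since $\mathcal N_t$ is Lagrangian, $\partial/\partial y_k$ is therefore tangent to it. Hence $\mathcal N_t=N_t\times\R^{m-2}$. The surface $N_t$ is contractible, so it is diffeomorphic to $\R^2$ and exact. On the ball of radius $|t|/2$ it consists of three graphs, which converge to distinct affine planes as $t\to-\infty$. By monotonicity its entropy is $3$. This proves b).

\medskip\noindent\emph{Absence of self-similarity.} On a translator \eqref{eq-jlt} we have $|H|=|e^\perp|\leq1$, with equality at the vertex. By Lemmas \ref{lem-ends} and \ref{lem-slow}, $|H|\to0$ as the distance from the vertex tends to infinity. The cutoffs change $|H|$ by $O(e_R)$, and by \eqref{eq-uinf} the passage from $Z_t$ to $N_t$ changes it by $O(\delta)$.

For large $R$ and small $\mu$, it follows that $h_t:=\sup_{N_t}|H|$ lies in $[\frac34,\frac54]$. Moreover, the set
\[ K_t:=\{p\in N_t:|H(p)|\geq h_t/2\} \]
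lies within a bounded distance of the two vertices and contains a point near each. Thus
\[ h_t\operatorname{diam}K_t\ \text{ is finite for every }t,\text{ and tends to }\infty\text{ as }t\to-\infty. \]
This quantity is invariant under rigid motions and dilations, so $N_t$ is not a soliton.

A similarity taking $\mathcal N_t$ to $\mathcal N_{t'}$ takes $K_t\times\R^{m-2}$ to $K_{t'}\times\R^{m-2}$. As $K_t$ and $K_{t'}$ are bounded, it preserves the direction of the factor $\R^{m-2}$, and so it also preserves the quantity above. Hence $\mathcal N_t$ is not a soliton either.
\end{proof}

\end{document}
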